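\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\Ex}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\PP}{\mathcal P}
\DeclareMathOperator{\Aff}{Aff}

\title[Simplices in arbitrary finite fields]{On the sharp exponent for simplices in arbitrary finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $E\subset\F_q^d$, let $T_k(E)$ be the set of tuples $(\|x_i-x_j\|)_{0\le i<j\le k}$ with $x_0,\dots,x_k\in E$. We prove that if $4\le k\le d$, $d-k$ is even, and $|E|\ge q^{\frac{d+k}{2}-1+\frac1k+\varepsilon}$, then $|T_k(E)|\ge cq^{\binom{k+1}{2}}$. This holds for every odd prime power $q$, and the exponent is best possible. Together with the known case of odd $d-k$, it determines the Erd\H os--Falconer exponent for $k$-simplices for all $4\le k\le d$. We also show that subfields change the answer if one asks for almost all simplices: for $k=d\ge4$ the sharp exponent is then $d-1+\frac1{d-1}$.
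\end{abstract}
\maketitle

\section{Introduction}

Let $\F_q$ be a finite field of odd characteristic $p$, and put $\|x\|=x_1^2+\dots+x_d^2$ for $x\in\F_q^d$. The Erd\H os--Falconer distance problem asks how large $E\subset\F_q^d$ must be for the values $\|x-y\|$, $x,y\in E$, to fill a positive proportion of $\F_q$. Iosevich and Rudnev \cite{IR} obtained the exponent $(d+1)/2$, which is sharp in odd dimensions \cite{HIKR}. In even dimensions the expected exponent is $d/2$. Zhang \cite{Zh} reached $d/2+1/3$ for all $q$, and Pham, Shen, Tran, and Xue \cite{PSTX} reached $d/2$ over prime fields, up to a logarithmic factor.

Covert, Koh, and Pi \cite{CKP} studied the same question for functions of several points of $E$, in particular for the magnitudes $\|x_1\pm\dots\pm x_k\|$. We consider the function that records all distances among the points. For $k\le d$, define
\[
T_k(E)=\big\{(\|x_i-x_j\|)_{0\le i<j\le k}:\ x_0,\dots,x_k\in E\big\}\subset\F_q^{\binom{k+1}{2}}.
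\]
Apart from degenerate tuples, this is the set of congruence classes of $k$-simplices with vertices in $E$. If $\sum c_i=0$, then $\|\sum c_ix_i\|=-\sum_{i<j}c_ic_j\|x_i-x_j\|$. Hence $T_k(E)$ also describes the joint values of the magnitudes of all balanced sums of $k+1$ points.

\begin{question}\label{Q}
Determine the infimum $\alpha_{k,d}$ of the numbers $s$ for which there are $C,c>0$ such that, for every odd $q$ and every $E\subset\F_q^d$ with $|E|\ge Cq^s$, we have $|T_k(E)|\ge cq^{\binom{k+1}{2}}$.
\end{question}

The study of simplices in this setting goes back to Hart and Iosevich \cite{HI}. Chapman, Erdo\u gan, Hart, Iosevich, and Koh \cite{CEHIK} proved that $\alpha_{k,d}\le(d+k)/2$. Bennett, Hart, Iosevich, Pakianathan, and Rudnev \cite{BHIPR} developed a method based on the group of rigid motions and showed that
\[
d-1+\frac1d\le\alpha_{d,d}\le d-1+\frac2{d+1}.
\]
For $2\le k<d$, Pham, Shen, and Xue \cite{PSX2} proved that $\alpha_{k,d}=(d+k-1)/2$ when $d-k$ is odd, and that $\alpha_{k,d}\le\frac{d+k}2-1+\frac2{k+1}$ when $d-k$ is even. The even case, which includes $k=d$, is the subject of this paper.

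\subsection{Statement of results}
Our results hold for every nondegenerate quadratic form in place of $\|\cdot\|$.

\begin{theorem}\label{T1}
Let $4\le k\le d$ with $d-k$ even, and let $\varepsilon>0$. There is $c=c(d,\varepsilon)>0$ such that, for every odd prime power $q$ and every $E\subset\F_q^d$ with
\[
|E|\ge q^{\frac{d+k}{2}-1+\frac1k+\varepsilon},
\]
we have $|T_k(E)|\ge cq^{\binom{k+1}{2}}$. The exponent is sharp, so that $\alpha_{k,d}=\frac{d+k}{2}-1+\frac1k$.
\end{theorem}

Theorem \ref{T1} and \cite{PSX2} answer Question \ref{Q} whenever $4\le k\le d$. In particular, subfields do not raise the exponent. They do raise it if a positive proportion is replaced by almost all.

\begin{theorem}\label{T2}
Let $d\ge4$ and $E\subset\F_q^d$.
\begin{enumerate}
\item If $|E|/q^{d-1+\frac1{d-1}}\to\infty$, then $|T_d(E)|=(1-o(1))|T_d(\F_q^d)|$.
\item If $q=r^{d-1}$ for a prime power $r$, there is a set $E$ with $|E|=q^{d-1+\frac1{d-1}}$ and $|T_d(E)|\le(\frac23+o(1))|T_d(\F_q^d)|$.
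\end{enumerate}
\end{theorem}

\begin{remark}
The second statement is a counterpart of an example of Murphy and Petridis \cite{MP} for distances in the plane. Our proofs use $k\ge4$ in several places, and they do not settle Question \ref{Q} for $k\le3$. We also do not know whether the factor $q^\varepsilon$ in Theorem \ref{T1} can be replaced by a constant.
\end{remark}

\subsection{Outline of the paper}
As in \cite{BHIPR}, we estimate moments of $|E\cap gE|$ over rigid motions $g$. In Section \ref{S2} we show that, outside a small set of motions, a large intersection is already visible in a single one-dimensional projection. This leads to affine maps of $\F_q$ that send many points of one set into another. The Szemer\'edi--Trotter theorem of Lewko \cite{Le}, proved independently over prime fields by Miao and Xie \cite{MX}, controls such maps only when the characteristic is large. In Section \ref{S3} we follow Lewko's interpolation argument in any characteristic, and show that it fails only because of vector spaces over subfields. Section \ref{S4} deals with these vector spaces and proves the theorems.

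\section{Discrete Fourier analysis and related lemmas}\label{S2}

We write $X\lesssim Y$ if $X\le CY$ with $C$ depending only on $d$ and $\varepsilon$, and $X\asymp Y$ if $X\lesssim Y\lesssim X$. The symbol $\Ex$ denotes an average. In this section $V$ is a space of dimension $d\ge4$ over $\F_q$ with a nondegenerate symmetric bilinear form $x\cdot y$, and $\|x\|=x\cdot x$.

\subsection{Discrete Fourier analysis}
Fix a nontrivial additive character $\chi$ of $\F_q$, and put $\widehat f(m)=\Ex_xf(x)\chi(-m\cdot x)$. A \emph{density} is a function $f\ge0$ on $V$ with $\Ex f=1$. If $f\le B$, the Plancherel theorem gives $\sum_m|\widehat f(m)|^2\le B$.

Let $G$ be the group of motions $g(x)=\theta x+z$ with $\theta\in O(V)$ and $z\in V$. Recall that $|G|\asymp q^{\binom{d+1}{2}}$.

\begin{lemma}\label{orbits}
The orbits of $O(V)$ on nonzero vectors are determined by the norm and have size $\asymp q^{d-1}$. Its orbits on linearly independent pairs are determined by the Gram matrix and have size $\asymp q^{2d-3}$.
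\end{lemma}

\begin{proof}
The orbits are described by Witt's theorem. In a nondegenerate space of dimension $n\ge2$, the number of nonzero vectors of a given norm is $0$ or $\asymp q^{n-1}$, and it is $(1+o(1))q^{n-1}$ if $n\ge3$; see \cite[Theorems 6.26 and 6.27]{LN}. For pairs $(m,n)$ we may assume that the Gram matrix is diagonal, with $\|m\|\ne0$ unless the matrix is zero. We choose $m$ first. We then count $n$ in $m^\perp$ if $\|m\|\neq0$, and through its image in $m^\perp/\F_qm$ otherwise.
\end{proof}

\subsection{Evaluation of the counting function}
For a density $f$, define
\[
X(g)=\Ex_xf(x)f(gx),\qquad Y=X-1.
\]
Then $\Ex_gX=1$ and $0\le X\le\max f$. We attach the subscript $i$ to the objects associated with a density $f_i$. The first lemma is the starting point of \cite{BHIPR}.

\begin{lemma}\label{count}
We have $|T_d(V)|\asymp q^{\binom{d+1}{2}}$. If $f_0,f_1$ are densities supported on $E\subset V$, then
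\[
|T_d(E)|\ge\Big(\frac1{\Ex X_0^dX_1}-O(q^{-1})\Big)|T_d(V)|.
\]
\end{lemma}

\begin{proof}
Let $\phi$ be the average over $G$ of the function $f_1(x_0)f_0(x_1)\cdots f_0(x_d)$ on $V^{d+1}$. Then $\Ex\phi=1$ and $\Ex\phi^2=\Ex X_0^dX_1$. By the Cauchy--Schwarz inequality, the support of $\phi$ occupies a proportion at least $1/\Ex\phi^2$ of $V^{d+1}$. Each tuple in it is congruent to a tuple from $E$. Affinely dependent tuples form a proportion $O(q^{-1})$ of $V^{d+1}$. Their Gram matrices are singular, so they give $O(q^{\binom{d+1}2-1})$ elements of $T_d(V)$. Every other element of $T_d(V)$ comes from exactly $|G|$ tuples. Both claims follow.
\end{proof}

Let $\mathcal D$ contain one generator of each one-dimensional subspace of $V$. Fourier inversion gives
\[
Y=\sum_{v\in\mathcal D}Y_v,\qquad Y_v(g)=\sum_{m\in\F_q^*v}\widehat f(m)\overline{\widehat f(\theta^{-1}m)}\,\chi(m\cdot z).
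\]
For fixed $\theta$, the function $X_v=1+Y_v$ is the conditional expectation of $X$ given $z\cdot v$. To write it in physical space, put $\mu_v(y)=q^{-d}\sum_{x\cdot v=y}f(x)$. If $\theta^{-1}v=sv'$ with $v'\in\mathcal D$, then
\begin{equation}\label{Xv}
X_v(g)=q\sum_{y\in\F_q}\mu_{v'}(y)\mu_v(sy+z\cdot v).
\end{equation}

\begin{lemma}\label{moments}
Let $f\le B\le q$ be a density. Then the three quantities
\[
\Ex Y^2=\sum_v\Ex Y_v^2,\qquad\Ex\sum_{v\ne w}Y_v^2Y_w^2,\qquad\Big|\Ex\Big(Y^3-\sum_vY_v^3\Big)\Big|
\]
are all $\lesssim B^2q^{1-d}$.
\end{lemma}

\begin{proof}
Put $a(m)=|\widehat f(m)|^2$ for $m\ne0$, and $a(0)=0$. Let $a_t=\sum_{\|m\|=t}a(m)$, so that $\sum_ta_t\le B$. By Lemma \ref{orbits}, the first quantity is
\[
\Ex_\theta\sum_ma(m)a(\theta^{-1}m)\lesssim B^2q^{1-d}.
\]
For $v\ne w$ the variables $z\cdot v$ and $z\cdot w$ are independent. Thus the second quantity is
\[
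\Ex_\theta\sum_{m,n\text{ independent}}a(m)a(n)a(\theta^{-1}m)a(\theta^{-1}n)\lesssim B^4q^{3-2d}\le B^2q^{1-d}.
\]

For $t=(t_1,t_2,t_3)$, let $U(t)$ be the sum of $\widehat f(m_1)\widehat f(m_2)\widehat f(m_3)$ over the pairwise independent triples with $m_1+m_2+m_3=0$ and $\|m_i\|=t_i$. If there are such triples, they form one orbit. Averaging first over $z$ and then over $\theta$, we see that the third quantity is $\lesssim q^{3-2d}\sum_t|U(t)|^2$. We claim that
\begin{equation}\label{tri}
|U(t)|^2\lesssim q^{d-3}a_{t_1}a_{t_2}a_{t_3}\quad\text{unless $d=4$ and $t=0$}.
\end{equation}
By symmetry we may assume that $t_2\ne0$ if $t\ne0$. The Cauchy--Schwarz inequality gives
\[
|U(t)|^2\le a_{t_3}\sum\sqrt{a(m)a(n)a(m')a(n')},
\]
where $\|m\|=\|m'\|=t_1$, $\|n\|=\|n'\|=t_2$, $m+n=m'+n'$, and $\|m+n\|=t_3$. For each $\lambda\in\F_q^*$, the terms with $n'=\lambda m$ contribute at most $a_{t_1}a_{t_2}$, by the Cauchy--Schwarz inequality in $n$ and then in $m$. The same holds for $n=\lambda m'$. Since $q\le q^{d-3}$, these terms are acceptable.

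We bound each remaining term by $\frac12(a(m)a(n')+a(m')a(n))$. By symmetry it suffices to show that an independent pair $(m,n')$ admits $O(q^{d-3})$ choices of $n$. The conditions fix $n\cdot m$ and $n\cdot(m-n')$, so $n$ lies in a flat of dimension $d-2$. The equation $\|n\|=t_2$ has at most $2q^{d-3}$ solutions in this flat, unless it holds identically. In that case the direction space $W$ of the flat is totally isotropic and $n\in W^\perp$. This forces $d=4$ and $W=W^\perp$, and hence $t_2=0$. So \eqref{tri} holds. The terms it covers contribute $\lesssim B^3q^{-d}\le B^2q^{1-d}$.

Finally, let $d=4$ and $t=0$. For a subspace $W$, put $F_W(x)=\sum_{m\in W\setminus\{0\}}\widehat f(m)\chi(m\cdot x)$. Then $1+F_W$ is an average of translates of $f$, so $|\Ex F_W^3|\le B\sum_{m\in W}a(m)$. We have
\[
U(0)=\sum_W\Big(\Ex F_W^3-\sum_{\ell\subset W}\Ex F_\ell^3\Big),
\]
where $W$ runs over the totally isotropic planes and $\ell$ over one-dimensional subspaces. Each $\ell$ lies in at most two such planes, so $|U(0)|\le4B^2$. This term contributes $\lesssim B^4q^{-5}\le B^2q^{-3}$.
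\end{proof}

The next lemma says that a large value of $Y$ is usually due to a single direction.

\begin{lemma}\label{max}
Let $f\le B\le q$ be a density, and put $M=\max(1,\max_vY_v)$. Then
\[
\Ex\,Y^3\one_{Y>2M}\lesssim B^2q^{1-d}.
\]
\end{lemma}

\begin{proof}
Put $P=\sum_{v\ne w}Y_v^2Y_w^2$ and
\[
D=Y^3-\sum_vY_v^3-3\sum_{v:\,Y_v>1}Y_v^2(Y-Y_v).
\]
The last sum has mean zero, since $Y-Y_v$ has conditional mean zero given $\theta$ and $z\cdot v$. By Lemma \ref{moments}, it suffices to prove the pointwise bound
\begin{equation}\label{pointwise}
Y^3\one_{Y>2M}\le8D+C\Big(Y^2+\sum_vY_v^2+P\Big).
\end{equation}
Recall that $Y\ge-1$. If $M=1$, then $D\ge Y_+^3-Y^2-\sum_vY_v^2$, and \eqref{pointwise} follows.

Suppose that $M=Y_u>1$. Let $\Sigma$ be the sum of $Y_v^2$ over all $v\ne u$ with $Y_v>1$. Then $\sum_{v\ne u}Y_v^3\le P$, $M\Sigma\le P$, and $\Sigma^{3/2}\le\Sigma^2\le2P$. Since $Y^3-M^3-3M^2(Y-M)=(Y-M)^2(Y+2M)$, we obtain
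\[
D\ge(Y-M)^2(Y+2M)-P-3Y_+\Sigma.
\]
If $Y\le2M$, this is at least $-7P$. If $Y>2M$, the first term is at least $Y^3/4$, while $3Y\Sigma\le Y^3/8+C\Sigma^{3/2}$. In both cases \eqref{pointwise} holds.
\end{proof}

\section{Results on rich affine maps}\label{S3}

Let $\Aff$ be the group of invertible affine maps of $\F_q$. For an additive subgroup $H\subset\F_q$, the set $F(H)=\{s\in\F_q:sH\subset H\}$ is a subfield, and $H$ is a vector space over it. If $S$ is a coset of $H$, we write $F(S)=F(H)$. This field is unchanged when an element of $\Aff$ is applied to $S$. The aim of the section is the following result.

\begin{proposition}\label{rich}
There is an absolute constant $C$ with the following property. Let $A,A'\subset\F_q$ and $m=|A||A'|$. Let $\kappa\ge4$ be an integer, and let $r_0\ge2$. Call $\gamma\in\Aff$ \emph{structured} if there is a coset $S$ of an additive subgroup such that
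\[
|F(S)|\ge r_0\quad\text{and}\quad|A\cap S|\,|A'\cap\gamma S|\ge\frac{\kappa|S|}4.
\]
Then the number of maps $\gamma$ that satisfy $|\gamma A\cap A'|\ge\kappa$ and are not structured is at most
\[
C\,\frac m\kappa\Big(r_0+\frac{m^2}{\kappa^4}\Big).
\]
\end{proposition}

We need two lemmas. The first is an $L^2$ estimate of the kind used by Vinh \cite{Vi}.

\begin{lemma}\label{coset}
Let $S,S'$ be cosets of additive subgroups such that $\mathcal G=\{\gamma\in\Aff:\gamma S=S'\}$ is nonempty. Put $r=|F(S)|$ and $h=|S|$. Then $|\mathcal G|=(r-1)h$. For functions $u,u'\ge0$ on $\F_q$, we have
\begin{equation}\label{out}
\sum_{\gamma\in\mathcal G}\sum_{y\notin S}u(y)u'(\gamma y)\le\sum_yu(y)\sum_yu'(y).
\end{equation}
The function $J(\gamma)=\sum_{y\in S}u(y)u'(\gamma y)$ has mean $\overline J=h^{-1}\sum_Su\sum_{S'}u'$ on $\mathcal G$, and
\begin{equation}\label{in}
\sum_{\gamma\in\mathcal G}(J(\gamma)-\overline J)^2\le h\sum_yu(y)^2\sum_yu'(y)^2.
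\end{equation}
\end{lemma}

\begin{proof}
After affine changes of variable we may assume that $S=S'=H$ is a subgroup. Then $\mathcal G$ consists of the maps $y\mapsto sy+t$ with $s\in F(H)^*$ and $t\in H$. If $y\notin H$, the value $sy+t$ determines $(s,t)$, which gives \eqref{out}. The mean of $J$ over $t$ is $\overline J$ for each $s$. Let $\widetilde u$ and $\widetilde{u'}$ be the unnormalized Fourier transforms on $H$. By the Plancherel theorem, the left side of \eqref{in} is
\[
h^{-1}\sum_s\sum_{\xi\ne1}|\widetilde u(\xi\circ s)|^2|\widetilde{u'}(\xi)|^2.
\]
The group $F(H)^*$ acts freely on the nontrivial characters $\xi$ of $H$. So a second use of the Plancherel theorem gives \eqref{in}.
\end{proof}

Let $\K$ be the algebraic closure of $\F_q$. Put $b=y-zx$, so that $\K[x,y,z]=\K[x,z,b]$. Following \cite{Le}, we regard $z$ as a slope. We say that $\Phi\in\K[x,y,z]$ \emph{contains} the line $y=z_0x+b_0$ if $\Phi(x,z_0x+b_0,z_0)$ is the zero polynomial. Let $n_\Phi(P)$ be the number of such lines through $P\in\K^2$. We call $P$ a \emph{base point} of $\Phi$ if $\Phi(P,z)$ is the zero polynomial. At any other point, $n_\Phi(P)\le\deg_z\Phi$.

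Part (1) of the next lemma is Lewko's multiplicity estimate, adapted to inseparable polynomials.

\begin{lemma}\label{frob}
Let $\Phi\notin\K[z,b]$ be irreducible, of total degree $\alpha$ in $x,y$ and of degree $\beta$ in $z$. Let $\omega\ge1$ be the largest power of $p$ with $\Phi\in\K[x^\omega,z,b]$, and put $\delta=\alpha/\omega\ge1$.
\begin{enumerate}
\item We have $\sum_P(n_\Phi(P)-\beta-\omega)_+\le\alpha^2$.
\item A nonvertical line with more than $\delta$ base points is contained in $\Phi$.
\item Suppose that $\beta<\omega$. There are nonzero polynomials $\Gamma,\Gamma'$ in two variables, of degree at most $\delta$ in the first and at most $\beta$ in the second, with the following property. If the line $x=a$ has more than $\delta$ base points, then $\Gamma(a^\omega,a)=0$. If the line $y=a$ has more than $\delta$ base points, then $\Gamma'(a^\omega,a)=0$.
\end{enumerate}
\end{lemma}

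\begin{proof}
Write $\Phi=U(x^\omega,z,b)$. Then $U$ has degree at most $\delta$ in its first variable, which proves (2).

For (1), let $P=(a,a')$ and expand $\Phi(a+u,a'+zu,z)=\sum_ic_i(z)u^i$. This polynomial is nonzero. Otherwise $\Phi$ would be a constant multiple of $b+za-a'\in\K[z,b]$. Each $c_i$ has degree at most $\beta+i$ and vanishes at $n_\Phi(P)$ slopes. Hence the order of vanishing $o_P$ at $u=0$ is at least $n_\Phi(P)-\beta$.

Let $U_1$ be the derivative of $U$ in its first variable, and put $\Psi=U_1(x^\omega,z,b)$. By the maximality of $\omega$, we have $\Psi\ne0$. It is the coefficient of $u^\omega$ in $\Phi(x+u,y+zu,z)$, so its degree in $x,y$ is less than $\alpha$. Thus $\Phi$ and $\Psi$ are coprime in $\K(z)[x,y]$. On the line through $P$ of slope $z$, the restriction of $\Psi$ is the derivative of the restriction of $\Phi$ with respect to $u^\omega$. Both therefore vanish at $P$ to order at least $(o_P-\omega)_+$ along this line. This is a lower bound for their intersection multiplicity at $P$, and B\'ezout's theorem over $\overline{\K(z)}$ gives (1).

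For (3), we use $b^\omega=y^\omega-z^\omega x^\omega$ to write
\[
\Phi=\sum_{0\le i<\omega}b^i\,\Theta_i(x^\omega,y^\omega,z).
\]
In each monomial of the $i$th summand, the least nonnegative residues modulo $\omega$ of the exponents of $x$ and $y$ add up to $i$. So different summands do not cancel. It follows that $\Theta_i$ has degree at most $\delta$ in its first two variables and at most $\beta-i$ in $z$. In particular, $\Theta_i=0$ for $i>\beta$.

Now $\Phi(x,y,0)=\sum_{i\le\beta}y^i\Theta_i(x^\omega,y^\omega,0)$ is nonzero and vanishes at all base points. Regard it as a polynomial of degree at most $\delta$ in $x^\omega$. Any nonzero coefficient has the form $\Gamma'(y^\omega,y)$ with $\Gamma'$ as required. The coefficient of $z^\beta$ in $\Phi$ has the same form with $x$ and $y$ interchanged, and it gives $\Gamma$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rich}]
Let $R$ be the set of maps to be counted. We identify them with their graphs and may assume that $R\ne\emptyset$. Put
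\[
n=|R|,\qquad D=m/\kappa,\qquad t=m/\kappa^2,\qquad\nu=n/D,\qquad L=10^4.
\]
Since $\kappa\le|A|,|A'|$, we have $t\ge1$ and $|A|,|A'|\le D$. Also $mt=\kappa Dt=D^2$. Suppose, for a contradiction, that $\nu>288L^4(r_0+t^2)$.

On each line $\gamma\in R$ mark exactly $\kappa$ points of $A\times A'$. An \emph{incidence} is a pair $(P,\gamma)$ with $P$ marked on $\gamma$. Let $\deg P$ be the number of incidences at $P$. There are $n\kappa=m\nu$ incidences in all. At least half of them occur in the set $\PP=\{P:\deg P\ge\nu/2\}$.

\smallskip
\emph{Step 1: a polynomial of small degree.}
Select each line of $R$ independently with probability $\sigma=L^3t/\nu$. Let $n_0$ be the number of selected lines, and let $s(P)$ be the number of their incidences at $P$. Put
\[
\PP_0=\{P\in\PP:s(P)\le8\sigma\deg P+1\},\qquad I_0=\sum_{P\in\PP_0}s(P).
\]
Note that $s(P)\le9\sigma\deg P$ on $\PP_0$. For $P\in\PP$ the expectation of $s(P)(s(P)-1)$ is at most $(\sigma\deg P)^2$. So the expectation of $s(P)\one_{P\notin\PP_0}$ is at most $\frac18\sigma\deg P$. Since $\sigma n\kappa=L^3D^2$, the expectation of $I_0-\kappa n_0/4$ is at least $(\frac7{16}-\frac14)L^3D^2$. We fix a selection with
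\begin{equation}\label{I0}
I_0\ge\frac{\kappa n_0}4+\frac{L^3D^2}8.
\end{equation}
As $I_0\le9L^3D^2$, we have $n_0\le36L^3Dt$.

Let $\alpha_0=\lceil LD\rceil$ and $\beta_0=\lfloor2n_0/\alpha_0\rfloor\le72L^2t$. The polynomials of degree at most $\alpha_0$ in $x,y$ and at most $\beta_0$ in $z$ form a space of dimension greater than $n_0(\alpha_0+1)$. Hence some nonzero member contains all the selected lines. Assign each selected line to one of its irreducible factors $\Phi_j$ that contains the line. Let $\alpha_j,\beta_j$ be the degrees of $\Phi_j$.

A factor in $\K[z,b]$ has at most one base point. For each other factor, take $\omega_j$ from Lemma \ref{frob}, let $\PP_j$ be its set of base points in $\PP_0$, and put $I_j=\sum_{P\in\PP_j}\min(s(P),\omega_j)$. Lemma \ref{frob}(1) gives
\[
I_0\le n_0+m\beta_0+\alpha_0^2+\sum_jI_j.
\]
By \eqref{I0}, we get $\sum_jI_j\ge L^3D^2/16$. Since $\sum_j\alpha_j\le2LD$, some $j$ satisfies $I_j\ge L^2D\alpha_j/32$. We write $\Phi,\alpha,\beta,\omega,\delta,\PP_*$ for the data of this factor, and put
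\[
W=\sum_{P\in\PP_*}\deg P.
\]
Then $|\PP_*|\le2W/\nu$. The inequalities $I_j\le\omega|\PP_*|$ and $I_j\le9\sigma W$ yield
\begin{equation}\label{W}
W\ge L^2n\delta/64,\qquad W\ge L^3D\alpha t.
\end{equation}

\smallskip
\emph{Step 2: $\omega$ is large.}
We return to the whole of $R$. By Lemma \ref{frob}(2), the lines of $R$ that are not contained in $\Phi$ have at most $n\delta$ incidences in $\PP_*$. By Lemma \ref{frob}(1) and \eqref{W}, every $\mathcal Q\subset\PP_*$ satisfies
\begin{equation}\label{Qbound}
\sum_{P\in\mathcal Q}\deg P\le n\delta+\alpha^2+(\beta+\omega)|\mathcal Q|\le\frac W{16}+(\beta+\omega)|\mathcal Q|.
\end{equation}
Take $\mathcal Q=\PP_*$. Since $\beta\le72L^2t\le\nu/8$, we find that $\omega\ge\nu/4>\beta$. So Lemma \ref{frob}(3) provides $\Gamma$ and $\Gamma'$, which we regard as plane curves.

\smallskip
\emph{Step 3: most maps carry a component of $\Gamma$ to a component of $\Gamma'$.}
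Let $\gamma(x)=z_0x+b_0$ act on $\K^2$ by $(X,x)\mapsto(z_0^\omega X+b_0^\omega,z_0x+b_0)$. This action preserves the degree of a curve in each variable, and it sends $(a^\omega,a)$ to $((\gamma a)^\omega,\gamma a)$. Whenever $(a^\omega,a)\in\Gamma$, fix an irreducible component $\Gamma_{(a)}$ through this point. Define $\Gamma'_{(a')}$ in the same way. Starting from the $W$ incidences in $\PP_*$, we make three deletions.

First, delete those at points whose row or column has at most $\delta$ points of $\PP_*$. There are at most $2D\delta$ such points. By \eqref{Qbound}, we lose at most $W/16+4D\alpha\le W/8$ incidences. At each remaining point $(a,a')$, both $\Gamma_{(a)}$ and $\Gamma'_{(a')}$ are defined.

Second, delete $((a,a'),\gamma)$ if $\gamma\Gamma_{(a)}\ne\Gamma'_{(a')}$, or if $\Gamma_{(a)}$ is a line $X=\mathrm{const}$. For each $\gamma$, B\'ezout's theorem in $\mathbb P^1\times\mathbb P^1$, summed over pairs of components, shows that there are at most $2\delta\beta$ incidences of the first kind. There are at most $\delta$ of the second kind. The total loss is at most
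\[
n\delta(2\beta+1)\le4D\alpha(2\beta+1)\le580L^2D\alpha t\le W/8.
\]

Third, delete the incidences at points where fewer than $\nu/8$ are left. This loses at most $W/4$. At least $W/2$ incidences survive.

\smallskip
\emph{Step 4: subspaces.}
Let $\Gamma_i$ be a component that occurs in a surviving incidence, with degree $\delta_i$ in $X$ and $\beta_i\ge1$ in $x$. Let $G_i$ be its stabilizer in $\Aff$, and let $H_i\subset\F_q$ be the group of translations in $G_i$. Since $\beta_i<\omega$, the polynomial $\Gamma_i(x^\omega,x)$ is nonzero. Its set of roots is nonempty and invariant under $G_i$. Therefore $|H_i|\le\omega\delta_i+\beta_i$, and
\[
\sum_i|H_i|\le\alpha+\beta\le2\alpha.
\]

Let $(a,a')$ be a surviving point with $\Gamma_{(a)}=\Gamma_i$. At least $\nu/8$ maps send $a$ to $a'$ and $\Gamma_i$ to $\Gamma'_{(a')}$. So at least $\nu/8$ elements of $G_i$ fix $a$. Their slopes are distinct, and they preserve $H_i$ by conjugation. Thus $|F(H_i)|\ge\nu/8\ge r_0$. If two elements of $G_i$ with slopes $s,s'\ne1$ fix $a$ and $a_1$ respectively, then their commutator is the translation by $\pm(1-s)(1-s')(a-a_1)$. Hence $a-a_1\in H_i$. It follows that all these points $a$ lie in one coset $S_i$ of $H_i$.

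In the same way, each occurring component $\Gamma'_{i'}$ gives a coset $S'_{i'}$, and there are at most $\beta$ indices $i'$. Each surviving incidence $((a,a'),\gamma)$ has a type $(i,i')$, for which $a\in S_i$ and $\gamma S_i=S'_{i'}$.

Fix a type that occurs, and apply Lemma \ref{coset} to $S_i,S'_{i'}$ with $u=\one_A$ and $u'=\one_{A'}$. A map $\gamma$ carries at most $J(\gamma)\le|S_i|$ incidences of this type. The maps in $R$ are not structured, so $\overline J<\kappa/4$. By \eqref{out}, at most $2D$ of the maps in $R\cap\mathcal G$ have $J(\gamma)<\kappa/2$. For the others we have $J(\gamma)\le8(J(\gamma)-\overline J)^2/\kappa$, and by \eqref{in} their values of $J$ add up to at most $8D|S_i|$. So there are at most $10D|S_i|$ incidences of this type. Summing over the types and using \eqref{W}, we obtain
\[
W/2\le20D\alpha\beta\le1440L^2D\alpha t\le1440W/L.
\]
This is a contradiction.
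\end{proof}

\section{Proofs of main theorems (Theorems \ref{T1} and \ref{T2})}\label{S4}

We first work with $k=d\ge4$, in the setting of Section \ref{S2}. Let $E\subset V$. Let $\pi$ be the uniform probability measure on $E$, and put
\[
N=|E|/q^{d-1},\qquad B=q/N,\qquad f=B\one_E.
\]
We assume that $N\ge32$. For a triple $\tau=(v,v',\gamma)\in\mathcal D\times\mathcal D\times\Aff$, define
\[
I(\tau)=\sum_y\mu_v(y)\mu_{v'}(\gamma y).
\]
Both $\mu_v$ and $I$ are bounded by $1/N$. For fixed $v$, each value of $(\theta^{-1}v,z\cdot v)$ has probability $\lesssim q^{-d}$. So \eqref{Xv} gives, for every function $\psi\ge0$,
\begin{equation}\label{transfer}
\sum_v\Ex\,\psi(X_v)\lesssim q^{-d}\sum_\tau\psi(qI(\tau)).
\end{equation}
The same holds for functions of $(X_v,X_{0,v},X_{1,v})$, given two further densities $f_0,f_1$.

We use the following fact twice. If finitely many sets $Z$ satisfy $\pi(Z)\ge\eta$, and $\pi(Z\cap Z')\le\eta^2/2$ for distinct $Z,Z'$, then
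\begin{equation}\label{disjoint}
\sum_Z\pi(Z)\le2.
\end{equation}
Indeed, if $\Sigma$ denotes the sum, then $\Sigma^2\le\int(\sum_Z\one_Z)^2\,d\pi\le\Sigma+\Sigma^2/2$.

Put $\lambda_0=q^{-2/d}$. Let $\mu_v^\sharp$ be the restriction of $\mu_v$ to the points where $\mu_v\ge\lambda_0/4$, and let $\rho_v$ be its total mass. Define $I^\sharp$ from the measures $\mu_v^\sharp$ as $I$ is defined from the $\mu_v$.

\begin{lemma}\label{low}
We have $\sum_v\rho_v\le2$, and $I^\sharp\ge I/2$ whenever $I>\lambda_0$. For every $\lambda>0$,
\[
\sum_{\tau:\,\lambda_0<I\le\lambda}I^{d+1}\lesssim qN^{-2d}+\lambda^{d-1}.
\]
\end{lemma}

\begin{proof}
Two distinct affine hyperplanes meet in a set of measure at most $1/(Nq)\le\lambda_0^2/32$. So the first claim follows from \eqref{disjoint}. The second holds because $I-I^\sharp\le\lambda_0/2$. For the third, write $I^\sharp=\sum_yp_y$ with $p_y=\mu_v^\sharp(y)\mu_{v'}^\sharp(\gamma y)$. If $I\le\lambda$, then
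\[
(I^\sharp)^{d+1}\lesssim\sum_yp_y^{d+1}+\lambda^{d-1}\sum_{y\ne y'}p_yp_{y'}.
\]
The image of one point leaves $q-1$ choices for $\gamma$, and the images of two points determine $\gamma$. Hence the sum over $\gamma$ of the right side is at most $\rho_v\rho_{v'}(qN^{-2d}+\lambda^{d-1})$. It remains to sum over $v$ and $v'$.
\end{proof}

Subfields can make $\sum I^{d+1}$ too large for Theorem \ref{T1}. We get around this by taking the vertices from two suitably chosen subsets of $E$. A splitting of this kind was used in \cite{BHIPR} to handle isotropic lines in the plane.

\begin{lemma}\label{key}
Suppose that $q^{1/d+\varepsilon}\le N\le q^{1/2}$ and that $q$ is large in terms of $d$ and $\varepsilon$. There are densities $f_0,f_1\lesssim f$ such that
\[
\sum_{\tau:\,I>\lambda_0}I_0I_1I^{d-1}\lesssim q^{-1}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: heavy slabs.}
There are at most $1/\varepsilon$ subfields $F$ with $r=|F|\ge q^\varepsilon$. For such a field, a \emph{heavy $F$-slab} is a set $Z=\{x:x\cdot v\in S\}$, where $v\in\mathcal D$ and $S$ is a coset of an additive subgroup, such that
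\[
F(S)=F,\qquad\pi(Z)\ge r^{-1/4},\qquad|S|\le r^{1/4}N.
\]
Since $\pi(Z)\le|S|/N$, we have $r^{-1/4}N\le|S|\le r^{1/4}N$. As $|S|$ is a power of $r$, it has the same value $h=h_F<q$ for all heavy $F$-slabs. Distinct heavy $F$-slabs are thus distinct affine $F$-subspaces of $V$ of the same dimension, and
\begin{equation}\label{overlap}
\pi(Z\cap Z')\le\frac h{rN}\le r^{-3/4}.
\end{equation}
By \eqref{disjoint}, their measures add up to at most $2$.

Among the fields that have a heavy slab, call $F$ \emph{thin} if $h^d\le q$, and \emph{thick} otherwise. Both $h$ and $q$ are powers of $r$, so
\begin{equation}\label{thick}
h^d\ge qr\quad\text{if $F$ is thick}.
\end{equation}

For each thin $F$, list the heavy $F$-slabs $Z_1,Z_2,\dots$ in order of decreasing measure. Partition $V$ into the blocks $Z_j\setminus\bigcup_{l<j}Z_l$ and the remaining single points. Every block has measure at most $q^{-\varepsilon}$. Color all blocks of all these partitions independently and uniformly with $0$ or $1$. Let $E_i$ be the set of points of $E$ whose block has color $i$ in every partition. If there are $l_0$ thin fields, then $\pi(E_i)$ has mean $2^{-l_0}$ and variance at most $l_0q^{-\varepsilon}$. We may therefore fix a coloring with $\pi(E_0),\pi(E_1)\gtrsim1$. Let $f_i$ be the uniform density on $E_i$. Then $f_i\lesssim f$ and $I_i\lesssim I$.

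A heavy $F$-slab $Z$ is preceded by at most $2/\pi(Z)$ slabs. Let $i$ be the color opposite to that of its block. By \eqref{overlap} and $h\le N$,
\begin{equation}\label{color}
\pi(E_i\cap Z)\le\frac2{r\pi(Z)}\quad\text{if $F$ is thin}.
\end{equation}

\smallskip
\emph{Step 2: most triples match two heavy slabs.}
By Lemma \ref{low}, the triples with $I\le q^{-1/(d-1)}$ contribute $\lesssim q^{-1}$. We divide the others into $O(\log q)$ levels
\[
\lambda<I\le2\lambda,\qquad\lambda=\frac1{KN},\qquad K=2,4,8,\dots,
\]
where $\lambda>q^{-1/(d-1)}/2$. Since $N^{-d}\le q^{-1-d\varepsilon}$, we may neglect any contribution to a level that is $\lesssim N^{-d}q^\varepsilon(\log q)^{O(1)}$. In particular, we may neglect $NK^{d+1}q^\varepsilon(\log q)^{O(1)}$ triples at level $K$.

Split the support of each $\mu_v^\sharp$ into $O(\log q)$ sets on which $w/2<\mu_v\le w$, with $w=2^{-j}/N$. Let $\tau$ have level $K$. As $I^\sharp>\lambda/2$, there are such sets $A$ for $v$ and $A'$ for $v'$, with weights $w$ and $w'$, for which
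\[
|\gamma A\cap A'|\ge\kappa:=\Big\lceil\frac\lambda{\Lambda ww'}\Big\rceil.
\]
Here $\Lambda$ is a suitable constant multiple of $(\log q)^2$. We have $\kappa\ge\lambda N^2/\Lambda\ge4$. The number $m=|A||A'|\le4\rho_v\rho_{v'}/(ww')$ satisfies
\[
m/\kappa\le4\Lambda\rho_v\rho_{v'}KN,\qquad m/\kappa^2\le4\Lambda^2K^2.
\]
Apply Proposition \ref{rich} with $r_0=K^dq^\varepsilon$, and sum over $v,v',A,A'$. Since $d\ge4$ and $\sum_v\rho_v\le2$, the number of triples for which $\gamma$ is not structured is negligible.

For each remaining triple there is a coset $S$ with $r=|F(S)|\ge K^dq^\varepsilon$ and
\[
\mu_v(S)\,\mu_{v'}(\gamma S)\ge\frac{\lambda|S|}{16\Lambda}.
\]
Each factor on the left is at most $\min(1,|S|/N)$. Thus
\begin{equation}\label{relevant}
\mu_v(S),\ \mu_{v'}(\gamma S)\ge\frac1{16\Lambda K},\qquad|S|\le16\Lambda KN.
\end{equation}
As $r^{1/4}\ge16\Lambda K$, the slabs $Z$ and $Z'$ defined by $(v,S)$ and $(v',\gamma S)$ are heavy $F(S)$-slabs. For each $K$ there are $\lesssim\Lambda^2K^2$ pairs $(Z,Z')$ satisfying \eqref{relevant}. For each pair, the map $\gamma$ lies in the set $\mathcal G$ of Lemma \ref{coset}.

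\smallskip
\emph{Step 3: thin fields.}
Fix such a pair with $F$ thin, and take $i$ as in \eqref{color}. Then $\mu_{i,v}(S)\lesssim\Lambda K/r$, so Lemma \ref{coset} gives
\[
\sum_{\gamma\in\mathcal G}I_i\le1+r\mu_{i,v}(S)\lesssim\Lambda K.
\]
At level $K$ we have $I_0I_1I^{d-1}\lesssim\lambda^dI_i$. All thin pairs together contribute $\lesssim\Lambda^3K^3\lambda^d\le\Lambda^3N^{-d}$, which is negligible.

\smallskip
\emph{Step 4: thick fields.}
Fix a pair with $F$ thick, and apply Lemma \ref{coset} to $\mu_v$ and $\mu_{v'}$. Here $\overline J=\pi(Z)\pi(Z')/h$. If $\tau$ has level $K$ and $I>4\overline J$, then either $I-J>\lambda/4$ or $J-\overline J>\lambda/2$. By \eqref{out}, \eqref{in}, and \eqref{relevant}, the number of such $\gamma$ is
\[
\lesssim\lambda^{-1}+hN^{-2}\lambda^{-2}\lesssim\Lambda K^3N.
\]
Over all pairs this gives $\lesssim\Lambda^3K^5N$ triples, a negligible number.

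We sum the triples with $I\le4\overline J$ over all levels at once. By \eqref{thick}, those belonging to a given thick field contribute
\[
\lesssim\sum_{Z,Z'}rh\Big(\frac{\pi(Z)\pi(Z')}h\Big)^{d+1}\le4rh^{-d}\le\frac4q.
\]
There are at most $1/\varepsilon$ fields, so the proof is complete.
\end{proof}

The last lemma reduces the dimension. It is a form of the extraction method of Pham, Shen, and Xue \cite{PSX1,PSX2}, and we include a proof.

\begin{lemma}\label{extract}
Let $\dim V=k+2j$ with $k\ge4$, and let $E\subset V$ with $|E|\le q^{k+j}$. There is a subset $E'$ of a nondegenerate space of dimension $k$ such that $|E'|\gtrsim q^{-j}|E|$ and $T_k(E')\subset T_k(E)$.
\end{lemma}

\begin{proof}
Put $d=k+2j$. For $s\ne0$ the matrix $(\chi(s\|x-y\|))_{x,y}$ has operator norm $q^{d/2}$. Averaging over $s\in\F_q$, we see that at most $|E|^2/q+q^{d/2}|E|$ pairs in $E^2$ have $\|x-y\|=0$. Let $U$ be a uniformly random totally isotropic subspace of dimension $j$. By Lemma \ref{orbits}, it contains a given nonzero isotropic vector with probability $\lesssim q^{j+1-d}$. So, for some $U$, the number of pairs with $x-y\in U$ is
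\[
\lesssim|E|+q^{j-d}|E|^2+q^{j+1-d/2}|E|\lesssim|E|.
\]
By the Cauchy--Schwarz inequality, $E$ meets $\gtrsim|E|$ cosets of $U$. One of the $q^j$ cosets of $U^\perp$ contains $\gtrsim q^{-j}|E|$ of them. We translate this coset to $U^\perp$ and project its points of $E$ to the nondegenerate space $U^\perp/U$. Both operations preserve distances.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}
We must show that $|E|\ge q^{\frac{d+k}2-1+\frac1k+\varepsilon}$ implies $|T_k(E)|\gtrsim q^{\binom{k+1}{2}}$, and that the exponent cannot be lowered.

\begin{proof}
We may assume that $\varepsilon$ is small and $q$ is large. By passing to subsets, applying Lemma \ref{extract}, and halving $\varepsilon$, we may also assume that $k=d$ and $q^{1/d+\varepsilon}\le N\le q^{1/2}$. Take $f_0,f_1$ from Lemma \ref{key}. By Lemma \ref{count}, it suffices to prove that $\Ex X_0^dX_1\lesssim1$.

Let $M_0=\max(1,\max_vY_{0,v})$. Where $Y_0>2M_0$ we have $X_0^dX_1\lesssim B^{d-2}Y_0^3$. By Lemma \ref{max}, this region contributes $\lesssim B^dq^{1-d}=qN^{-d}\le1$. Elsewhere we have
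\[
X_0^d\lesssim1+\sum_vY_{0,v}^d\one_{Y_{0,v}>1}.
\]
Multiply by $X_1$, and in the term indexed by $v$ condition on $\theta$ and $z\cdot v$. This gives
\[
\Ex X_0^dX_1\lesssim1+\sum_v\Ex\,X_{1,v}Y_{0,v}^d\one_{Y_{0,v}>1}.
\]
Recall that $X_{i,v}\lesssim X_v$. By Lemma \ref{moments}, the part of the sum where $X_v\le q\lambda_0$ is
\[
\lesssim(q\lambda_0)^{d-1}\sum_v\Ex Y_{0,v}^2\lesssim\lambda_0^{d-1}B^2=q^{2/d}N^{-2}\le1.
\]
By \eqref{transfer} and Lemma \ref{key}, the rest is $\lesssim q\sum_{I>\lambda_0}I_0I_1I^{d-1}\lesssim1$. This proves the lower bound for $|T_k(E)|$.

For $k=d$ the matching lower bound on the exponent is due to \cite{BHIPR}. In general, let $q=p$ be prime and $j=(d-k)/2$. Choose a totally isotropic subspace $U$ of dimension $j$. Write $U^\perp=U\oplus V_1\oplus\F_pe$ as an orthogonal sum, with $\dim V_1=k-1$. For $n<p$, put
\[
E=U+V_1+\{e,2e,\dots,ne\},\qquad|E|=np^{\frac{d+k}2-1}.
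\]
The Gram matrix of the edges $x_i-x_0$ of a $k$-simplex in $E$ is the sum of a singular symmetric matrix and $\|e\|aa^{\mathsf T}$, where $a$ is an integer vector in $(-n,n)^k$. Hence $|T_k(E)|\lesssim n^kp^{\binom{k+1}{2}-1}$. This is $o(p^{\binom{k+1}{2}})$ whenever $n=o(p^{1/k})$.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}
In the present notation, statement (1) says that $E$ determines almost all $d$-simplices when $N^{d-1}/q\to\infty$. Statement (2) says that this can fail when $N^{d-1}=q$.

\begin{proof}
(1) Pointwise we have
\[
|Y|^{d+1}\lesssim Y^2+B^{d-2}Y^3\one_{Y>2M}+\sum_vY_v^{d+1}\one_{Y_v>1}.
\]
Split the last sum at $X_v=q\lambda_0$ as before. Lemmas \ref{moments} and \ref{max}, together with \eqref{transfer} and Lemma \ref{low} for $\lambda=1/N$, give
\[
\Ex|Y|^{d+1}\lesssim qN^{-d}+q^{2/d}N^{-2}+q^2N^{-2d}+qN^{1-d}=o(1).
\]
Thus $\Ex X^{d+1}=1+o(1)$, and Lemma \ref{count} with $f_0=f_1=f$ applies.

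(2) Let $q=r^{d-1}$. Choose $v\ne0$ with $\|v\|=0$, and put $E=\{x:x\cdot v\in\F_r\}$, so that $|E|=rq^{d-1}$. Let $e_1,\dots,e_d$ be a uniformly random basis of $V$. The class of the simplex $(0,e_1,\dots,e_d)$ is then uniform among the nondegenerate classes. If this class occurs in $E$, there is a nonzero isotropic $w$ with $w\cdot e_i\in\F_r$ for all $i$. In other words, $\zeta\ge1$, where $\zeta$ counts the points $[a]\in\mathbb P^{d-1}(\F_r)$ for which $\sum_ia_ie_i^*$ is isotropic. Here $(e_i^*)$ is the dual basis, which is also uniformly random.

There are $(1+o(1))q$ points $[a]$. For $l\le3$, any $l$ linearly independent points are all counted with probability $(1+o(1))q^{-l}$. Collinear triples of distinct points form a proportion $o(1)$ of all triples. Such a triple is counted only if it spans a totally isotropic plane, which has probability $O(q^{-3})$ by Lemma \ref{orbits}. Hence $\binom\zeta l$ has expectation $1/l!+o(1)$ for $l\le3$. The Bonferroni inequality shows that $\zeta\ge1$ has probability at most $1-\frac12+\frac16+o(1)=\frac23+o(1)$. The degenerate classes are negligible, so (2) follows.
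\end{proof}

\end{document}
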